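\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathtools,esint,enumerate}
\usepackage{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\dbar}{\bar\partial}
\newcommand{\loc}{_{\mathrm{loc}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem*{Claim}{Claim}
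\numberwithin{equation}{section}

\title[Rigidity of Green's function in the plane]{On the rigidity of Green's function\\ for Borel potentials in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(V:\Omega\to[0,+\infty]\) be an arbitrary Borel function on a smooth bounded domain \(\Omega\subset\R^2\) and let \(O\subset\Omega\) be open. We prove that the restriction to \(O\times O\) of the Green's function of \(-\Delta+V\) determines each Sobolev-connected component that intersects \(O\), together with the potential in that component. This solves the planar Calder\'on problem with local data for all nonnegative potentials, Dirichlet obstacles included. We deduce that the problem is stable without any a priori bound: one modulus of continuity serves for all such potentials. We also show that in each component a sign-changing solution either vanishes identically or has no zero of infinite order.
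\end{abstract}

\subjclass[2020]{Primary: 35J10, 35R30, 35B60; Secondary: 30C62, 31A15, 31C40}
\keywords{Schr\"odinger operator, singular potential, Green's function, Calder\'on problem, unique continuation}

\maketitle

\section{Introduction and main results}

Let \(\Omega\subset\R^2\) be a bounded domain with smooth boundary. Given a Borel function \(V:\Omega\to[0,+\infty]\) and \(f\in L^2(\Omega)\), the equation \(-\Delta u+Vu=f\) with zero boundary values has a variational solution \(\zeta_f\), the minimizer of
\[
v\in W_0^{1,2}(\Omega)\longmapsto\int_\Omega\bigl(|\nabla v|^2+Vv^2-2fv\bigr).
\]
The kernel \(G\in L^2(\Omega\times\Omega)\) of the map \(f\mapsto\zeta_f\) is the \emph{Green's function} of \(-\Delta+V\). Throughout the paper, Sobolev functions are identified with their precise representatives.

Orsina and Ponce~\cite{OP} determined where \(G\) is positive. Let \(S=\{\zeta_1=0\}\) be the zero-set of the torsion function. Then \(\Omega\setminus S\) splits in a unique way into at most countably many disjoint sets that are Sobolev-open and Sobolev-connected. We call them the \emph{components} of \(V\). The universal zero-set \(Z\) of \cite{OP} is the union of \(S\) and some of these components. We only need two facts from \cite[Sections~9--12]{OP}: a component has density one at each of its points and, for every Borel set \(E\subset\Omega\),
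\begin{equation}\label{eqOP}
\{\zeta_{\chi_E}>0\}\ \text{is the union of the components \(D\) such that \(|D\cap E|>0\).}
\end{equation}

A positive source in a small open set \(O\) is thus felt everywhere in the components that intersect \(O\), however singular \(V\) may be. We ask how much information travels along with this positivity. Can one recover these components, and the potential in them, from measurements made in \(O\)? Does the alternative of the strong maximum principle persist for solutions that change sign? Two examples show what has to be taken into account.

\begin{example}\label{exWall}
Let \(B\Subset\Omega\) be a disc and let \(V\ge1/d(\cdot,\partial B)^2\). Functions of finite energy vanish on \(\partial B\). Hence the values of \(V\) in \(B\) have no influence on the Green's function outside \(B\); compare \cite[Section~4]{GLU}.
\end{example}

\begin{example}\label{exDense}
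Take a dense sequence \((a_i)_{i\in\N}\) in \(\Omega\) and let
\[
p(x)=\sum_{i\in\N}2^{-i}\log\frac{\diam\Omega}{|x-a_i|}.
\]
Let \(V=+\infty\) in the dense open set \(\{p>t\}\) and let \(V\) be any nonnegative summable function elsewhere. Then all components have empty interior. On the other hand, the product of \((t-p)^+\) with a cut-off function has finite energy, so the components cover almost all of \(\{p<t\}\); see \cite[Section~4]{OP}. For large \(t\), this is most of \(\Omega\).
\end{example}

Our main result says that the separation seen in Example~\ref{exWall} is the only obstruction to recovering the potential. We write \(G_j\) for the Green's function of \(-\Delta+V_j\).

\begin{theorem}\label{thmUniqueness}
Let \(V_1,V_2:\Omega\to[0,+\infty]\) be Borel functions and let \(O\subset\Omega\) be a non-empty open set. Then
\[
G_1=G_2\quad\text{almost everywhere in \(O\times O\)}
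\]
if and only if the components of \(V_1\) and of \(V_2\) that intersect \(O\) are the same and \(V_1=V_2\) almost everywhere in each of them.
\end{theorem}

We prove a version of this theorem for all capacitary measures (Proposition~\ref{propMeasures}), which also covers cracks and arbitrary quasi-open domains. That class is compact for the convergence of Green's functions. Uniqueness in the whole class therefore has a consequence that uniqueness for integrable potentials, or for closed obstacles, does not give. To our knowledge it is new even for smooth potentials:

\begin{theorem}\label{thmStability}
For every non-empty open set \(O\subset\Omega\) there exists a nondecreasing function \(\omega:[0,+\infty)\to[0,+\infty)\), with \(\omega(t)\to0\) as \(t\to0\), such that
\[
\norm{G_1-G_2}_{L^2(\Omega\times O)}\le\omega\bigl(\norm{G_1-G_2}_{L^2(O\times O)}\bigr)
\]
for all Borel functions \(V_1,V_2:\Omega\to[0,+\infty]\).
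\end{theorem}

The function \(\omega\) depends only on \(\Omega\) and \(O\). Suppose that the potentials are locally summable and let \(u_j\) be the solution with datum \(\chi_O\). Then \(V_1u_1-V_2u_2=\Delta(u_1-u_2)\), so the theorem controls the absorption term \(Vu\) in \(W^{-2,2}(\Omega)\). By Example~\ref{exWall}, one cannot replace \(\Omega\times O\) by \(\Omega\times\Omega\) in general. One can do so at any fixed locally summable potential, with no restriction on the competing ones:

\begin{corollary}\label{corConvergence}
Let \(V\in L^1\loc(\Omega)\) be nonnegative and let \(V_n:\Omega\to[0,+\infty]\) be Borel functions. If \(G_n\to G\) in \(L^2(O\times O)\) for some non-empty open set \(O\), then \(G_n\to G\) in \(L^2(\Omega\times\Omega)\).
\end{corollary}

The measurements can also be made on the boundary. For \(g\in H^{1/2}(\partial\Omega)\), let \(\Lambda_V(g)\in[0,+\infty]\) be the infimum of \(\int_\Omega(|\nabla v|^2+Vv^2)\) among all \(v\in W^{1,2}(\Omega)\) with trace \(g\). This is the quadratic form of the Dirichlet-to-Neumann map.

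\begin{corollary}\label{corBoundary}
Let \(V_1,V_2:\Omega\to[0,+\infty]\) be Borel functions and let \(\Gamma\subset\partial\Omega\) be a non-empty open arc. Assume that \(\Lambda_{V_1}(g)=\Lambda_{V_2}(g)\) for every \(g\) with compact support in \(\Gamma\). Then, whenever this value is finite, the two minimizers are the same function \(u\), and \(V_1=V_2\) almost everywhere in \(\{u\ne0\}\). In particular, if \(V_1\in L^1(\Omega)\), then \(V_1=V_2\) almost everywhere in \(\Omega\).
\end{corollary}

Let us compare with earlier work on the planar Calder\'on problem. With data on the entire boundary, Nachman~\cite{Nachman} and Isakov and Nachman~\cite{IN} treated \(L^p\) potentials, \(p>1\), under a positivity assumption on the operator. Bukhgeim~\cite{Bukhgeim} removed this assumption for more regular potentials. The full range \(p>1\) was recently reached by Feizmohammadi~\cite{Feizmohammadi} and, as reported there, independently by C\^arstea and Wang. Astala and P\"aiv\"arinta~\cite{AP} solved the problem for measurable conductivities \(\gamma\) that are bounded above and below. Degenerate conductivities are allowed in \cite{ALP}, under doubly exponential integrability of \(\gamma+1/\gamma\), and in \cite{NRT}, when \(\log\gamma\in W^{1,2}\). For local data, uniqueness is due to Imanuvilov, Uhlmann and Yamamoto~\cite{IUY} for regular potentials and to Harrach~\cite{Harrach} for conductivities as in \cite{AP}. Liimatainen, Lin and Ola~\cite{LLO} recover an obstacle together with the surrounding potential. In all these results the coefficient is recovered in an open set where it satisfies some integrability condition, and in Example~\ref{exDense} there is no such set.

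The usual stability estimates for potentials require an a priori bound, for instance in a Sobolev space of positive order~\cite{BIY}. The idea of replacing smoothness by compactness for a variational convergence was used for conductivities with fixed ellipticity bounds in \cite{AC,FKR}. Since it rests on compactness, our proof gives no formula for \(\omega\). In view of Mandache's examples~\cite{Mandache}, a H\"older rate should not be expected.

The same tools answer our second question. We say that \(u\) \emph{vanishes to infinite order} at \(x\) if \(\int_{B_r(x)}u^2=O(r^n)\) as \(r\to0\), for every \(n\in\N\).

\begin{theorem}\label{thmContinuation}
Let \(V:\Omega\to[0,+\infty]\) be a Borel function, let \(W\in L^\infty(\Omega;\R)\) and let \(u\in W^{1,2}\loc(\Omega)\cap L^2\loc(\Omega;V\dif x)\) be a real function such that
\[
\int_\Omega\bigl(\nabla u\cdot\nabla\psi+(V-W)u\psi\bigr)=0
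\]
for every compactly supported \(\psi\) in the same space. Then, in each component \(D\) of \(V\), either \(u=0\) almost everywhere, or else \(u\ne0\) almost everywhere and \(u\) vanishes to infinite order at no point of \(D\).
\end{theorem}

This applies in particular to all eigenfunctions of \(-\Delta+V\). For potentials in the Kato class, unique continuation is due to Sawyer~\cite{Sawyer}. It fails for summable potentials that change sign~\cite{KN}, and functions that are merely finely harmonic need not be quasi-analytic~\cite{Lyons}.

Our arguments are two-dimensional and we make no claim in higher dimensions. In dimension one Theorem~\ref{thmUniqueness} is false, because the potential outside an interval acts on that interval through two numbers only.

We now describe the proof of Theorem~\ref{thmUniqueness}. After an inversion, the potential lives in the unit disc. Division by a nonnegative solution \(h\) leads to the conductivity \(h^2\), which may vanish on a large set. We approximate \(h^2\) by positive conductivities and use the exponentially growing solutions \(e^{ik\varphi(z,k)}\) of Astala and P\"aiv\"arinta, together with their degree argument in the variable \(k\). Their proof depends on the fact that \(\varphi(z,k)\to z\) as \(k\to\infty\), which breaks down in the presence of an obstacle. We do not try to identify the limits of \(\varphi\). Instead, we show that each of them is holomorphic in \(\{h>0\}\) in a Sobolev sense, and that such functions obey an identity principle. The phases of two potentials with the same data are then asymptotic \emph{to each other}. This suffices for a degree argument on small circles contained in \(\{h>0\}\).

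In Section~\ref{secGauge} we collect the properties of \(h\). The identity principle is established in Section~\ref{secIdentity}, and Theorem~\ref{thmContinuation} in Section~\ref{secContinuation}. Sections~\ref{secCGO} to~\ref{secDetermination} solve the inverse problem in the disc. The remaining statements are deduced in Section~\ref{secProofs}.

\section{The gauge of a capacitary measure}\label{secGauge}

A \emph{capacitary measure} in an open set \(U\) is a Borel measure \(m\), with values in \([0,+\infty]\), that vanishes on sets of \(W^{1,2}\) capacity zero. An example is \(V\dif x\). We write
\[
Q_m(v)=\int_U|\nabla v|^2+\int_Uv^2\dif m.
\]
An equation \(-\Delta u+mu-Wu=f\), with \(u\in W^{1,2}(U)\cap L^2(m)\), is always understood with test functions in \(W_0^{1,2}(U)\cap L^2(m)\).

We identify \(\R^2\) with \(\CC\) and write \(B_r=B_r(0)\) and \(\DD=B_1\). In this section, \(m\) is a capacitary measure in \(\DD\) carried by \(B_{1/2}\), and \(W\) is a real measurable function with \(|W|\le1\). Let
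\[
\cE_m(v,\psi)=\int_\DD(\nabla v\cdot\nabla\psi-Wv\psi)+\int_\DD v\psi\dif m.
\]
Since the first Dirichlet eigenvalue of \(\DD\) is larger than \(2\),
\begin{equation}\label{eqCoercive}
\cE_m(\psi,\psi)\ge\tfrac12Q_m(\psi)\quad\text{for every \(\psi\in W_0^{1,2}(\DD)\cap L^2(m)\).}
\end{equation}
The equation \(-\Delta h+mh-Wh=0\) therefore has a unique solution with \(h=1\) on \(\partial\DD\). We call it the \emph{gauge} of \(m\).

\begin{proposition}\label{propGauge}
The gauge satisfies \(0\le h\le2\), and \(\Delta h\ge-2\) in the sense of distributions. When \(W=0\), one has \(h\le1\). Moreover:
\begin{enumerate}[\rm(i)]
\item Let \(m'\ge m\) be a capacitary measure in \(\DD\). If \(-\Delta u+m'u-Wu=f\) in \(\DD\) and \(|u|\le A\) on \(\partial\DD\), then \(|u|\le Ah+\norm f_{L^\infty}\).
\item For every \(v\in W^{1,2}(\DD)\cap L^\infty(\DD)\),
\begin{equation}\label{eqGroundState}
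\cE_m(hv,hv)=\int_\DD h^2|\nabla v|^2+\cE_m(h,hv^2).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eqCoercive}, if \(v^+\in W_0^{1,2}(\DD)\) and \(\cE_0(v,v^+)\le0\), then \(v\le0\). The function \(b=2-|z|^2\) satisfies \(-\Delta b-Wb\ge2\). We apply the previous remark to
\[
v=-h,\qquad v=h-b,\qquad v=\pm u-Ah-\tfrac12\norm f_{L^\infty}\,b,
\]
and to \(v=h-1\) when \(W=0\). In each case \(v^+\) is dominated by \(|h|\) or by \(|u|\), so it is an admissible test function, and the terms involving the measures have the right sign. This gives the bounds on \(h\) and assertion~(i).

Next, test the equation of \(h\) with \(\phi\min\{h/\delta,1\}\), where \(\phi\in C_c^\infty(\DD)\) is nonnegative. Dropping the nonnegative terms and letting \(\delta\to0\), we get \(\Delta h\ge-Wh\ge-2\). Identity \eqref{eqGroundState} follows from the product rule.
\end{proof}

Thus \(h+|z|^2/2\) is a bounded subharmonic function, and every point is a Lebesgue point of \(h\). The set
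\[
P=\{h>0\}
\]
need not be open, but it contains many circles. This is a classical feature of planar potential theory.

\begin{proposition}\label{propCircles}
For every \(z_0\in P\) there exist \(r_0>0\) and a Borel set \(I\subset(0,r_0)\) such that
\[
\int_{(0,r_0)\setminus I}\frac{\dif r}r<\infty
\qquad\text{and}\qquad
h\ge\tfrac12h(z_0)\ \text{on \(\partial B_r(z_0)\) for every \(r\in I\).}
\]
\end{proposition}

\begin{proof}
Take \(z_0\) as the origin. By the Riesz decomposition, near \(0\) we have \(h(z)=H(z)+\int\log|z-\xi|\dif\nu(\xi)\), with \(H\) smooth and \(\nu\) a finite nonnegative measure. Since \(h(0)\) is finite, for \(|z|=r\) we get
\[
h(z)-h(0)\ge-Cr-\int\log^-\bigl|1-r/|\xi|\bigr|\dif\nu(\xi).
\]
The right-hand side is summable near \(0\) with respect to \(\dif r/r\), because \(\int_0^\infty\log^-|1-t|\dif t/t<\infty\). Chebyshev's inequality gives the conclusion.
\end{proof}

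We call \(\partial B_r(z_0)\) with \(r\in I\) a \emph{good circle} around \(z_0\). The union of the good circles has density one at \(z_0\).

We express connectedness through the following notion.

\begin{definition}
A measurable set \(E\) \emph{splits} a nonnegative function \(\eta\in W^{1,2}\loc\) whenever \(\chi_E\eta\in W^{1,2}\loc\).
\end{definition}

In this case \(\nabla(\chi_E\eta)=\chi_E\nabla\eta\), by locality of the gradient. Hence the sets that split \(\eta\) form a \(\sigma\)-algebra, and the functions split by \(E\) form a closed subset of \(W^{1,2}\loc\). If \(E\) splits \(\eta\), it also splits every \(\eta'\in W^{1,2}\loc\) with \(0\le\eta'\le C\eta\), because \(\chi_E\eta'=\min\{\eta',C\chi_E\eta\}\).

When \(W=0\), we extend \(h\) by \(1\) outside \(\DD\) and regard \(P\) as a subset of \(\CC\). Then \(h\) is positive and locally Lipschitz in \(\{|z|>1/2\}\).

\begin{lemma}\label{lemSplit}
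Assume that \(W=0\).
\begin{enumerate}[\rm(i)]
\item If \(E\) splits \(h\) in \(\CC\), then \(P\cap E\) or \(P\setminus E\) is negligible.
\item \(P\) splits every bounded nonnegative \(\psi\in W_0^{1,2}(\DD)\cap L^2(m)\).
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In the connected set \(\{|z|>1/2\}\), the function \(\chi_E\) belongs to \(W^{1,2}\loc\) and is therefore constant. Replacing \(E\) by its complement if necessary, we may assume that the constant is \(1\). Then \(\chi_Eh=1\) on \(\partial\DD\) and \(Q_m(\chi_Eh)\le Q_m(h)\). By uniqueness of the minimizer, \(\chi_Eh=h\).

(ii) Following Brezis and Ponce~\cite{BP}, we test the equation of \(h\) with \(\psi^2/(h+\delta)\). Young's inequality gives
\[
\int_\DD\frac{\psi^2|\nabla h|^2}{(h+\delta)^2}\le4Q_m(\psi).
\]
The functions \(\psi h/(h+\delta)\) are thus bounded in \(W^{1,2}(\DD)\), and they converge to \(\chi_P\psi\) as \(\delta\to0\).
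\end{proof}

\section{Identity principle}\label{secIdentity}

Assume that \(W=0\). We denote by \(\cA\) the space of functions \(\varphi:P\to\CC\) that are continuous for the Euclidean topology of \(P\), are bounded on bounded sets, and satisfy \(h\varphi\in W^{1,2}\loc(\CC)\). Here \(h\varphi\) is extended by zero outside \(P\). For every \(t>0\), the function
\begin{equation}\label{eqTruncation}
\varphi^{[t]}=\frac{h\varphi}{\max\{h,t\}}\in W^{1,2}\loc(\CC)
\end{equation}
agrees with \(\varphi\) in \(\{h\ge t\}\). This defines \(\nabla\varphi\) almost everywhere in \(P\), and \(h\nabla\varphi=\nabla(h\varphi)-\varphi\nabla h\). The next statement is a Sobolev form of the identity theorem for finely holomorphic functions~\cite{Fuglede}.

\begin{proposition}\label{propIdentity}
Let \(\varphi\in\cA\) satisfy \(\dbar\varphi=0\) almost everywhere in \(P\). Then either \(\varphi\equiv0\) in \(P\), or \(\varphi\ne0\) almost everywhere in \(P\). In the second case, for each \(z_0\in P\), the function \(\varphi\) has no zero on almost every good circle around \(z_0\).
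\end{proposition}

The proof uses an estimate for \(\log\log(1/|F|)\), of a kind that is familiar for mappings of finite distortion; see \cite{MV}. Let \(F\in W^{1,2}\loc\cap L^\infty\loc\) be complex-valued, with Jacobian \(J_F=|\partial F|^2-|\dbar F|^2\). Let \(\varrho\ge0\) be a bounded piecewise continuous function that vanishes near \(0\), and let \(\Theta(s)=\int_0^s\varrho\). Then the one-form
\begin{equation}\label{eqJacobian}
\beta=\frac{\Theta(|F|^2)}{|F|^2}\im(\overline F\dif F)
\qquad\text{satisfies}\qquad
\dif\beta=2\varrho(|F|^2)J_F\dif x_1\wedge\dif x_2
\end{equation}
in the sense of distributions. This is a direct computation when \(F\) is smooth and \(\varrho\) is continuous. The general case follows by approximating first \(F\) and then \(\varrho\).

\begin{lemma}\label{lemLogLog}
Let \(F\in W^{1,2}\loc(U)\cap L^\infty\loc(U)\) be complex-valued and let \(\eta\in W^{1,2}(U)\) be bounded, nonnegative and compactly supported. Assume that \(\eta|\dbar F|\le\alpha|F|\) for some \(\alpha\in L^2(U)\). Then:
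\begin{enumerate}[\rm(i)]
\item \(\{F=0\}\) splits \(\eta\).
\item Given \(z_0\), for almost every \(r\) such that \(\inf_{\partial B_r(z_0)}\eta>0\), the function \(F\) is continuous on \(\partial B_r(z_0)\) and vanishes there either everywhere or nowhere.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemLogLog}]
We may assume that \(|F|\le1/e\) near the support of \(\eta\). For an integer \(T\ge1\), let
\[
\ell_T=\min\{\log\log(1/|F|),T\}.
\]
Take \(\varrho(s)=1/(s\log^2s)\) for \(\exp(-2e^T)<s\le e^{-2}\), and \(\varrho=0\) otherwise. In this interval \(\Theta(s)\le1/|\log s|\) and \(4s\varrho(s)\le1\). Writing \(\varrho\) for \(\varrho(|F|^2)\), we thus have
\[
|\beta|\le\sqrt\varrho\,|\nabla F|,\qquad
|\nabla\ell_T|\le2\sqrt\varrho\,|\nabla F|,\qquad
4\eta^2\varrho\,|\dbar F|^2\le\alpha^2.
\]
Since \(|\nabla F|^2=2J_F+4|\dbar F|^2\), testing \eqref{eqJacobian} with \(\eta^2\) gives
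\[
\int\eta^2\varrho\,|\nabla F|^2\le2\int\eta\sqrt\varrho\,|\nabla F||\nabla\eta|+\int\alpha^2.
\]
Hence \(\int\eta^2|\nabla\ell_T|^2\) is bounded independently of \(T\).

The functions \(\eta\ell_T/T\) are then bounded in \(W^{1,2}(U)\) and converge to \(\chi_{\{F=0\}}\eta\), which proves (i). On almost every circle centered at \(z_0\), the function \(F\) is absolutely continuous and, by monotone convergence, the integrals of \(\eta^2|\nabla\ell_T|^2\) are bounded in \(T\). If \(\inf\eta>0\) on such a circle, the oscillation of \(\ell_T\) on it is bounded in \(T\). This proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propIdentity}]
Apply Lemma~\ref{lemLogLog} with \(F=\varphi^{[t]}\), \(\alpha=0\) and \(\eta=(h-t)^+\theta\), where \(\theta\) is any smooth cut-off function. The set \(\{\varphi=0\}\) splits \((h-t)^+\) for every \(t>0\), hence it splits \(h\). By Lemma~\ref{lemSplit}, either \(\varphi\ne0\) almost everywhere in \(P\) or \(\varphi=0\) almost everywhere in \(P\). In the latter case \(\varphi\equiv0\), because \(\varphi\) is continuous and \(P\) has density one at each of its points. The last assertion follows from Lemma~\ref{lemLogLog}~(ii) with \(t<h(z_0)/2\).
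\end{proof}

\section{Proof of Theorem~\ref{thmContinuation}}\label{secContinuation}

We begin with a local statement, in which \(|W|\le1\).

\begin{proposition}\label{propLocal}
Let \(m'\) be a capacitary measure in \(\DD\), let \(h\) be the gauge of its restriction \(m\) to \(B_{1/2}\), and let \(u\) be a bounded solution of \(-\Delta u+m'u-Wu=0\) in \(\DD\). Then:
\begin{enumerate}[\rm(i)]
\item If \(u\) vanishes to infinite order at \(z_0\in P\cap B_{1/2}\), then \(\{u=0\}\) has density one at \(z_0\).
\item \(\{u=0\}\) splits \(h\) in \(B_{1/2}\).
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{propGauge}, \(|u|\le Ah\) for some constant \(A\). As in the case of bounded potentials~\cite{KSW}, we introduce a stream function. For \(\phi\in C_c^\infty(B_{1/2})\), test the equation of \(u\) with \(h\phi\) and that of \(h\) with \(u\phi\). Subtracting, we see that \(h\nabla u-u\nabla h\) is divergence-free in \(B_{1/2}\). Hence there is a real function \(q\in W^{1,2}(B_{1/2})\) such that
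\[
\dbar q=i(h\,\dbar u-u\,\dbar h).
\]
Since \(\Delta q=2\det(\nabla u,\nabla h)\), Wente's lemma~\cite{Wente} shows that \(q\) is continuous. For \(c\in\R\), let \(w_c=hu+i(q-c)\). Then \(\dbar w_c=2u\,\dbar h\), and so
\[
h|\dbar w_c|\le|\nabla h|\,|w_c|.
\]
Thus Lemma~\ref{lemLogLog} applies to \(w_c\) with \(\eta=h\theta\), for any cut-off function \(\theta\) in \(B_{1/2}\).

\begin{Claim}
If \(u\) vanishes to infinite order at \(z_0\in P\cap B_{1/2}\) and \(c=q(z_0)\), then \(w_c\equiv0\) on almost every good circle around \(z_0\) contained in \(B_{1/2}\).
\end{Claim}

\begin{proof}[Proof of the Claim]
We may assume that \(c=0\). Since \(m'\) is nonnegative, we have Caccioppoli's inequality
\begin{equation}\label{eqCaccioppoli}
\int_{B_r(z_0)}|\nabla u|^2\le\frac C{r^2}\int_{B_{2r}(z_0)}u^2.
\end{equation}
It gives \(\int_{B_r(z_0)}|\nabla q|=O(r^n)\) for every \(n\). As \(q(z_0)=0\), Poincar\'e's inequality on dyadic discs yields
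\begin{equation}\label{eqFlat}
\int_{B_r(z_0)}(|u|+|q|)=O(r^n)\quad\text{for every \(n\in\N\).}
\end{equation}

For rational \(0<\delta<h(z_0)/2\), let
\[
F_\delta=\frac u{\max\{h,\delta\}}+iq.
\]
In \(\{h>\delta\}\), with \(v=u/h\), we have \(J_{F_\delta}=h^2|\nabla v|^2\) and \(|\nabla F_\delta|^2=(1+h^4)|\nabla v|^2\). In \(\{h\le\delta\}\), the bound \(|u|\le Ah\) gives
\[
h^2|\nabla F_\delta|^2+|J_{F_\delta}|\le C(|\nabla u|^2+|\nabla h|^2).
\]
Both \(\nabla u\) and \(\nabla h\) vanish almost everywhere in \(\{h=0\}\). Therefore,
\begin{equation}\label{eqDistortion}
h^2|\nabla F_\delta|^2\le17J_{F_\delta}+e_\delta,
\qquad\text{where \(e_\delta\to0\) in \(L^1(B_{1/2})\) as \(\delta\to0\).}
\end{equation}

Suppose that the Claim is false. By Lemma~\ref{lemLogLog}, \(w_0\) has no zero on the good circle \(\partial B_\rho(z_0)\) for a set of radii \(\rho\) of positive measure. For almost every such \(\rho\), the restriction of \(F_\delta\) to this circle is continuous, has no zero and does not depend on \(\delta\). Let \(d\) be its winding number and let \(a>0\) be a rational lower bound for its modulus.

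Given an integer \(T\ge1\), take \(\varrho(s)=1/s\) for \(a^2e^{-2T}<s<a^2\), and \(\varrho=0\) otherwise. By \eqref{eqJacobian} and Stokes' formula,
\[
\int_{B_\rho(z_0)}\varrho(|F_\delta|^2)J_{F_\delta}=2\pi dT.
\]
Only countably many parameters are involved, so we can fix \(\rho\) such that this holds for all \(\delta\) and \(T\). The function
\[
L=\min\{\log^+(a/|F_\delta|),T\}
\]
belongs to \(W_0^{1,2}(B_\rho(z_0))\) and satisfies \(|\nabla L|^2\le\varrho(|F_\delta|^2)|\nabla F_\delta|^2\). We extend it by zero. By \eqref{eqCoercive}, \eqref{eqGroundState} and \eqref{eqDistortion}, for \(\delta\) small enough in terms of \(T\),
\[
\int_\DD|\nabla(hL)|^2\le2\int_\DD h^2|\nabla L|^2\le CT,
\]
with \(C\) independent of \(T\). For \(r\le1/2\), the average of \(\psi\in W_0^{1,2}(\DD)\) over \(B_r(z_0)\) is at most \(C(\log(1/r))^{1/2}\norm{\nabla\psi}_{L^2}\). Hence,
\[
\fint_{B_r(z_0)}hL\le C\bigl(T\log(1/r)\bigr)^{1/2}.
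\]

Fix \(n\ge1\) and take \(r=e^{-j}\) and \(T=nj\). By Proposition~\ref{propCircles} and \eqref{eqFlat}, for large \(j\) we have \(h\ge h(z_0)/2\) and \(|F_\delta|\le ar^n\) in at least half of \(B_r(z_0)\). At these points \(L=T\). Thus \(h(z_0)\,nj\le4Cj\sqrt n\), which is false when \(n\) is large.
\end{proof}

The Claim implies (i). To prove (ii), we first recall from \cite{dFG} that \(u\) vanishes to infinite order at every density point \(z_0\) of \(\{u=0\}\). Indeed, by the H\"older and Sobolev--Poincar\'e inequalities and \eqref{eqCaccioppoli}, as \(r\to0\) we have
\[
\int_{B_r(z_0)}u^2\le Cr\,|B_r(z_0)\cap\{u\ne0\}|^{1/2}\int_{B_r(z_0)}|\nabla u|^2\le o(1)\int_{B_{2r}(z_0)}u^2.
\]
By the Claim, for almost every \(z_0\in\{u=0\}\cap P\cap B_{1/2}\) the level set \(\{q=q(z_0)\}\) then has positive measure. There are at most countably many such levels. In \(P\cap B_{1/2}\), the set \(\{u=0\}\) is therefore a countable union of sets \(\{w_c=0\}\), up to a negligible set. Each of them splits \(h\), by Lemma~\ref{lemLogLog}.
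\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmContinuation}]
The function \(|u|\) is a subsolution for \(-\Delta-W\), so \(u\) is locally bounded. Let \(E=\{u=0\}\). Given \(x\in\Omega\) and \(t>0\), take \(B_R(x)\Subset\Omega\) such that
\[
R^2\norm W_{L^\infty}\le1\quad\text{and}\quad R^2\norm{1-W\zeta_1}_{L^\infty}\le t.
\]
We rescale \(B_R(x)\) to \(\DD\) and apply Proposition~\ref{propLocal}. If \(h\) is the corresponding gauge, Proposition~\ref{propGauge} gives
\begin{equation}\label{eqTorsion}
(\zeta_1-t)^+\le\norm{\zeta_1}_{L^\infty}\,h\quad\text{in \(B_R(x)\).}
\end{equation}
Hence \(E\) splits \((\zeta_1-t)^+\) near \(x\). Since \(x\) and \(t\) are arbitrary, \(E\) splits \(\zeta_1\) in \(\Omega\), and then also \(\zeta_{\chi_E}\le\zeta_1\).

The function \(\chi_E\zeta_{\chi_E}\) thus belongs to \(W_0^{1,2}(\Omega)\), and it minimizes the functional that defines \(\zeta_{\chi_E}\). By uniqueness, \(\zeta_{\chi_E}=0\) almost everywhere outside \(E\). In view of \eqref{eqOP}, every component \(D\) satisfies \(|D\cap E|=0\) or \(|D\setminus E|=0\).

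If \(u\) vanishes to infinite order at \(x\in D\), we take \(t<\zeta_1(x)\) in \eqref{eqTorsion}. Then \(h(x)>0\), and \(E\) has density one at \(x\) by Proposition~\ref{propLocal}. So does \(D\), whence \(|D\cap E|>0\).
\end{proof}

\section{Exponentially growing solutions}\label{secCGO}

From now on \(W=0\). Let \(m_1,m_2\) be capacitary measures in \(\DD\) carried by \(B_{1/2}\), with gauges \(h_1,h_2\). For \(g\in H^{1/2}(\partial\DD)\), let \(\Lambda_j(g)\) be the minimum of \(Q_{m_j}\) among functions with trace \(g\). This section and the next two are devoted to

\begin{proposition}\label{propDisc}
If \(\Lambda_1=\Lambda_2\), then \(h_1=h_2\).
\end{proposition}

We rely on the following results of Astala and P\"aiv\"arinta; see \cite[Sections~4, 5 and~7]{AP} and \cite[Chapter~18]{AIM}. Let \(\gamma\) be a measurable function with \(0<c\le\gamma\le1\) and \(\gamma=1\) outside \(\DD\), and let \(\mu=(1-\gamma)/(1+\gamma)\). There exist continuous functions \(f_\pm:\CC\times\CC\to\CC\), with \(f_\pm(z,0)=1\), such that:
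\begin{enumerate}[(a)]
\item \(f_\pm(\cdot,k)\in W^{1,2}\loc(\CC)\) solves \(\dbar f_\pm=\pm\mu\,\overline{\partial f_\pm}\) and, as \(z\to\infty\),
\[
f_\pm(z,k)=e^{ikz}\bigl(1+b_\pm(k)/z+O(|z|^{-2})\bigr).
\]
\item \(\re(f_+\overline{f_-})>0\) everywhere.
\item The functions \(u_\pm=\re f_\pm+i\im f_\mp\) are of class \(C^1\) in \(k\), and
\[
\partial_{\bar k}u_\pm=\mp i\tau(k)\,\overline{u_\pm},
\qquad\text{where }\tau=\tfrac12(\overline{b_+}-\overline{b_-}).
\]
\end{enumerate}
We also need a consequence of the Stoilow factorization, from the same sources:
\begin{enumerate}[(a)]
\setcounter{enumi}{3}
\item If \(k\ne0\) and \(f\in W^{1,2}\loc(\CC)\) satisfies \(|\dbar f|\le\mu|\partial f|\) and \(f=e^{ikz}(1+O(1/|z|))\), then \(f=e^{ik\varphi}\), where \(\varphi\) is a quasiconformal homeomorphism of \(\CC\) with \(\varphi(z)=z+O(1/|z|)\).
\end{enumerate}
Finally, for real functions \(v\) and \(\tilde v\), the equation
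\begin{equation}\label{eqBeltrami}
\dbar F=\mu\,\overline{\partial F}
\end{equation}
for \(F=v+i\tilde v\) is equivalent to \(\dbar\tilde v=i\gamma\,\dbar v\). It implies that \(\operatorname{div}(\gamma\nabla v)=0\), and the tangential derivative \(\partial_T\tilde v\) on \(\partial\DD\) is the image of \(v\) under the Dirichlet-to-Neumann map of \(\gamma\).

For \(|\lambda|=1\), let
\[
f_\lambda=\frac{1+\lambda}2f_++\frac{1-\lambda}2f_-.
\]
If \(\lambda=e^{-2it}\), then \(e^{it}f_\lambda=f_+\cos t+if_-\sin t\) solves \eqref{eqBeltrami}. By (d), for \(k\ne0\) we can write \(f_\lambda=e^{ik\varphi_\lambda}\). We call \(\varphi_\lambda(\cdot,k)\) a \emph{phase}.

Phases are conformal outside \(\overline\DD\). By the classical estimates for univalent functions, they map \(\overline\DD\) into \(\overline{B_2}\) and their coefficient of \(1/z\) has modulus at most \(1\). They also satisfy \(\gamma|\nabla\varphi_\lambda|^2\le2J_{\varphi_\lambda}\). Hence,
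\begin{equation}\label{eqBounds}
|\varphi_\lambda(z,k)-z|\le\frac3{\max\{1,|z|\}},\qquad
\int_{B_R}\gamma|\nabla\varphi_\lambda|^2\le2\pi(R+3)^2,\qquad
|\tau(k)|\le|k|.
\end{equation}
These bounds do not involve the constant \(c\). The next observation also goes back to \cite{AP}.

\begin{lemma}\label{lemLogarithm}
The function \(\varphi_\lambda\) is continuous in \(\CC\times(\CC\setminus\{0\})\) and
\begin{equation}\label{eqArgument}
\bigl|\re\bigl(k(\varphi_\lambda-\varphi_1)\bigr)\bigr|\le\pi.
\end{equation}
Moreover, \(u_\pm=e^{\delta_\pm}\), where \(\delta_\pm\) is continuous in \(\CC\times\CC\) and \(\delta_\pm(z,0)=0\). For each sign, each \(z\) and each \(k\ne0\), there exists \(\lambda\) such that \(\delta_\pm(z,k)=ik\varphi_\lambda(z,k)\).
\end{lemma}

\begin{proof}
By (b), \(|f_+-f_-|<|f_++f_-|\). Let \(\ell\) be the continuous logarithm of \((f_++f_-)/2\) that vanishes for \(k=0\), and let
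\[
\xi=\frac{f_+-f_-}{f_++f_-},\qquad\xi'=\frac{\overline{f_+}-\overline{f_-}}{f_++f_-}.
\]
Then \(\ell+\Log(1+\lambda\xi)\) is a continuous logarithm of \(f_\lambda\). For fixed \(k\ne0\), it differs from \(ik\varphi_\lambda\) by an element of \(2\pi i\mathbb Z\), namely its own mean over \(\{|z|=2\}\). This mean is continuous in \(k\in\CC\) and vanishes at \(k=0\), so it is zero. Thus \(ik\varphi_\lambda=\ell+\Log(1+\lambda\xi)\), which gives the continuity and \eqref{eqArgument}. Finally, \(\delta_\pm=\ell+\Log(1\pm\xi')\) is a logarithm of \(u_\pm\), and \(|\xi'|=|\xi|\).
\end{proof}

We apply this construction to the conductivities
\[
\gamma_{j,n}=\max\{h_j,1/n\}^2,\qquad j=1,2,\quad n\ge1,
\]
and denote the resulting objects by \(f^j_{n,\pm}\), \(\varphi^j_{n,\lambda}\), \(\delta^j_{n,\pm}\) and \(\tau^j_n\). Until the end of Section~\ref{secDetermination},
\[
\text{\(h\) is the gauge of \(m_1+m_2\),}
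\]
and \(P\), \(\cA\) and the good circles refer to this function. By Proposition~\ref{propGauge}, \(h\le h_j\). In particular, \(h^2\le\gamma_{j,n}\).

\begin{proposition}\label{propCompactness}
The family of all phases \(\varphi^j_{n,\lambda}(\cdot,k)\) is equicontinuous at every point of \(P\). Every sequence \((\varphi_i)\) in this family has a subsequence that converges to some \(\varphi\in\cA\), uniformly on compact subsets of \(P\) and with \(h\nabla\varphi_i\rightharpoonup h\nabla\varphi\) in \(L^2\loc(\CC)\). If the corresponding frequencies satisfy \(|k_i|\to\infty\), then
\[
\dbar\varphi=0\quad\text{almost everywhere in \(P\).}
\]
\end{proposition}

\begin{proof}
Let \(z_0\in P\) and let \(\psi\) be a phase. Since \(\psi\) is a homeomorphism, for almost every good radius \(r>s\) we have
\[
\bigl(\diam\psi(B_s(z_0))\bigr)^2\le\Bigl(\int_{\partial B_r(z_0)}|\nabla\psi|\Bigr)^2\le\frac{8\pi r}{h(z_0)^2}\int_{\partial B_r(z_0)}h^2|\nabla\psi|^2.
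\]
We divide by \(r\), integrate over \(I\cap(s,r_0)\) and use \eqref{eqBounds}. As \(\int_I\dif r/r=\infty\), equicontinuity at \(z_0\) follows.

The Arzel\`a--Ascoli theorem now gives a subsequence that converges uniformly on compact subsets of \(P\) to a continuous function \(\varphi\). By \eqref{eqBounds}, \((h\varphi_i)\) is bounded in \(W^{1,2}\loc(\CC)\). Also \(\varphi_i\nabla h\to\varphi\nabla h\) in \(L^2\), since \(\nabla h=0\) almost everywhere outside \(P\). Hence \(\varphi\in\cA\) and \(h\nabla\varphi_i\rightharpoonup h\nabla\varphi\).

For the last assertion, let \(\psi\) be a phase with frequency \(k\) and conductivity \(\gamma_{j,n}=a^2\), where \(a>0\). For some real \(t\), the function \(F=e^{it}e^{ik\psi}=v+i\tilde v\) solves \eqref{eqBeltrami}. We use the classical substitution
\[
g=av+i\frac{\tilde v}a,\qquad\text{which satisfies}\qquad\dbar g=\frac{\dbar a}a\,\overline g.
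\]
We have \(\re(g/F)\ge a\) and \(|g/F|\le1/a\). Hence \(\sigma=\Log(g/F)\) belongs to \(W^{1,2}\loc(\CC)\), and
\[
|\sigma|\le\frac\pi2+\log\frac1a,\qquad|ik\,\dbar\psi+\dbar\sigma|\le\frac{|\nabla a|}a.
\]
Since \(h\le a\le1\), the product \(h|\sigma|\) is bounded by an absolute constant. For \(\phi\in C_c^\infty(\CC)\), an integration by parts gives
\[
|k|\,\Bigl|\int h^2\phi\,\dbar\psi\Bigr|\le\int|\sigma|\,|\dbar(h^2\phi)|+\int|\nabla h_j|\,|\phi|\le C_\phi,
\]
with \(C_\phi\) independent of the phase. If \(|k_i|\to\infty\), we conclude that \(h^2\,\dbar\varphi=0\).
\end{proof}

\section{Comparison of the phases}\label{secComparison}

In this section and the next we assume that \(\Lambda_1=\Lambda_2\). We take \(\Phi_n=\varphi^1_{n,1}\) as a reference phase. At high frequency, the phases of both measures are close to \(\Phi_n\) in \(P\), and \(\Phi_n\) separates the points of \(P\):

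\begin{proposition}\label{propPhases}
\leavevmode
\begin{enumerate}[\rm(i)]
\item For every compact set \(K\subset P\),
\[
\lim_{R\to\infty}\ \limsup_{n\to\infty}\ \sup\bigl|\varphi^j_{n,\lambda}(z,k)-\Phi_n(z,k)\bigr|=0,
\]
where the supremum is taken over \(z\in K\), \(|k|=R\), \(|\lambda|=1\) and \(j=1,2\).
\item For every \(z_0\in P\) and \(\rho>0\), there exist \(c>0\) and \(R_0>0\) such that, for every \(n\),
\[
|\Phi_n(z,k)-\Phi_n(z_0,k)|\ge c\quad\text{whenever \(|z-z_0|\ge\rho\) and \(|k|\ge R_0\).}
\]
\end{enumerate}
\end{proposition}

We first compare the solutions outside the disc. The gauges \(h_1\) and \(h_2\) are harmonic in \(\{1/2<|z|<1\}\) and have the same Cauchy data on \(\partial\DD\). Therefore,
\begin{equation}\label{eqAnnulus}
h_1=h_2\quad\text{in \(\{|z|>1/2\}\).}
\end{equation}

\begin{lemma}\label{lemDN}
The Dirichlet-to-Neumann maps of \(\gamma_{j,n}\) are uniformly bounded from \(H^{1/2}(\partial\DD)\) to \(H^{-1/2}(\partial\DD)\). As \(n\to\infty\), they converge weakly to an operator \(\Lambda\) that does not depend on \(j\).
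\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemDN}]
The bound follows from \(\gamma_{j,n}\le1\). By density and polarization, it suffices to consider the quadratic forms at a smooth function \(g\). They decrease to the infimum of \(\int_\DD h_j^2|\nabla v|^2\) among bounded \(v\in W^{1,2}(\DD)\) with trace \(g\). By \eqref{eqGroundState},
\[
\int_\DD h_j^2|\nabla v|^2=Q_{m_j}(h_jv)-\int_{\partial\DD}g^2\,\partial_\nu h_j.
\]
In view of \eqref{eqAnnulus}, it remains to check that the infimum of \(Q_{m_j}(h_jv)\) is \(\Lambda_j(g)\). It is clearly not smaller. Let \(u\) be the minimizer for \(\Lambda_j(g)\), so that \(|u|\le Ah_j\), and take \(v=u/\max\{h_j,\delta\}\). Then \(|h_jv|\le|u|\) and, as \(\delta\to0\),
\[
\nabla(h_jv)=\min\{h_j/\delta,1\}\nabla u+\frac u\delta\chi_{\{0<h_j<\delta\}}\nabla h_j\longrightarrow\nabla u\quad\text{in \(L^2(\DD)\).}\qedhere
\]
\end{proof}

\begin{lemma}\label{lemExterior}
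For every \(R>0\), as \(n\to\infty\) we have \(\tau^1_n-\tau^2_n\to0\) uniformly in \(\{|k|\le R\}\), and \(\varphi^2_{n,1}-\Phi_n\to0\) uniformly in \(\{|z|\ge2\}\times\{|k|=R\}\).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemExterior}]
It suffices to prove that
\begin{equation}\label{eqExterior}
f^1_{n,\pm}-f^2_{n,\pm}\to0\quad\text{uniformly in \(\{|z|=2\}\times\{|k|\le R\}\).}
\end{equation}
Indeed, the assertion on \(\tau\) then follows from Cauchy's formula. By \eqref{eqBounds} and the maximum principle, \(f^2_{n,+}/f^1_{n,+}\to1\) uniformly for \(|z|\ge2\), and \(ik(\varphi^2_{n,1}-\Phi_n)\) is the logarithm of this quotient that vanishes at infinity.

We use standard properties of quasiregular maps; see \cite[Chapter~5]{AIM}. Take \(n_i\to\infty\) and \(k_i\to k\). Let \(F^j_i=f^j_{n_i,+}(\cdot,k_i)\) in the case of the plus sign, and \(F^j_i=if^j_{n_i,-}(\cdot,k_i)\) in the case of the minus sign. These functions are locally uniformly bounded. By \eqref{eqAnnulus}, for large \(i\) they all solve the same uniformly elliptic equation \eqref{eqBeltrami} in \(U=\{|z|>3/4\}\). Along a subsequence, \(F^j_i\to F^j\) locally uniformly and in \(W^{1,2}\loc(U)\). The difference \(F=F^1-F^2\) solves the same equation and, by Lemma~\ref{lemDN},
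\[
\partial_T\im F=\Lambda(\re F)\ \text{on \(\partial\DD\)},\qquad F=e^{ikz}O(1/|z|)\ \text{at infinity.}
\]
We have to show that \(F\equiv0\).

Let \(H_n\) be the solution of \eqref{eqBeltrami} in \(\DD\), for the conductivity \(\gamma_{1,n}\), that has the same real part and the same mean as \(F\) on \(\partial\DD\). The sequence \((H_n)\) is bounded in \(W^{1,2}(U\cap\DD)\). By Lemma~\ref{lemDN}, any weak limit \(H\) has the same trace as \(F\) on \(\partial\DD\). Then \(H-F\), extended by zero outside \(\DD\), is quasiregular in \(U\) and so vanishes identically. Hence \(H_n\to F\) locally uniformly in \(U\cap\DD\).

If \(F\not\equiv0\), its zeros are isolated, and we can choose \(3/4<r<1\) such that \(F\ne0\) on \(\partial B_r\). By the argument principle in \(B_r\), the winding number of \(H_n\) along \(\partial B_r\) is nonnegative for large \(n\). The same then holds for \(F\). By the argument principle in annuli, \(F\) has nonnegative winding number along all large circles. But \(e^{-ikz}F\) is holomorphic near infinity and vanishes at infinity, so this number is negative. This contradiction proves \eqref{eqExterior}.
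\end{proof}

\begin{proof}[Proof of Proposition~\ref{propPhases}]
(i) If the assertion fails, there exist \(\epsilon>0\), an index \(j\) and sequences \((n_i)\), \((\lambda_i)\) and \((k_i)\), with \(|k_i|\to\infty\), such that the functions
\[
\psi_i=\varphi^j_{n_i,\lambda_i}(\cdot,k_i)-\Phi_{n_i}(\cdot,k_i)
\]
satisfy \(\max_K|\psi_i|\ge\epsilon\). Here \(n_i\) can be taken as large as we wish in terms of \(|k_i|\). By Lemma~\ref{lemExterior}, we may thus assume that \(\varphi^j_{n_i,1}(\cdot,k_i)-\Phi_{n_i}(\cdot,k_i)\to0\) in \(\{|z|\ge2\}\).

By Proposition~\ref{propCompactness}, along a subsequence \(k_i/|k_i|\to\kappa\) and \(\psi_i\to\psi\in\cA\) uniformly on compact subsets of \(P\), with \(\dbar\psi=0\). By \eqref{eqArgument}, \(\re(\kappa\psi)=0\) in \(\{|z|>2\}\). In this set \(\psi\) is holomorphic, and it tends to zero at infinity by \eqref{eqBounds}. Hence it vanishes there. Proposition~\ref{propIdentity} gives \(\psi\equiv0\) in \(P\), a contradiction.

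(ii) If the assertion fails, there exist phases \(\varphi_i=\Phi_{n_i}(\cdot,k_i)\) with \(|k_i|\to\infty\), and points \(z_i\) with \(|z_i-z_0|\ge\rho\), such that \(\varphi_i(z_i)-\varphi_i(z_0)\to0\). We may assume that \(\varphi_i\to\varphi\) as in Proposition~\ref{propCompactness}. By \eqref{eqBounds}, \(\varphi\) is not constant. Proposition~\ref{propIdentity} then provides a good circle \(C\) around \(z_0\), of radius less than \(\rho\), on which \(\varphi\ne\varphi(z_0)\). The curve \(\varphi_i(C)\) separates \(\varphi_i(z_0)\) from \(\varphi_i(z_i)\). Therefore,
\[
|\varphi_i(z_i)-\varphi_i(z_0)|\ge\min_C|\varphi_i-\varphi_i(z_0)|\longrightarrow\min_C|\varphi-\varphi(z_0)|>0,
\]
a contradiction.
\end{proof}

\section{Determination of the gauge}\label{secDetermination}

We now let \(n\to\infty\) at fixed frequency. By (c), Lemma~\ref{lemLogarithm} and \eqref{eqBounds},
\begin{equation}\label{eqDelta}
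\partial_{\bar k}\delta^j_{n,\pm}=\mp i\tau^j_n\exp(-2i\im\delta^j_{n,\pm})
\quad\text{and}\quad
|\delta^j_{n,\pm}(z,k)|\le|k|(|z|+3).
\end{equation}
These functions are thus locally uniformly H\"older continuous in \(k\). By Proposition~\ref{propCompactness}, the functions \(f^j_{n,\pm}\), and with them \(\exp\delta^j_{n,\pm}\), are equicontinuous in \(z\) at each point of \(P\), locally uniformly in \(k\). By the bound in \eqref{eqDelta}, the same holds for the continuous logarithms \(\delta^j_{n,\pm}\).

We can therefore restrict \(n\) to a subsequence along which:
\begin{itemize}
\item \(\delta^j_{n,\pm}\) converges to a continuous function \(\delta^j_\pm\), uniformly on compact subsets of \(P\times\CC\);
\item \(\tau^1_n\) and \(\tau^2_n\) converge weakly\(^*\) in \(L^\infty\loc(\CC)\), to the same limit \(\tau\) by Lemma~\ref{lemExterior};
\item for every integer \(k\ge1\), \(\varphi^j_{n,1}(\cdot,k)\) converges to some \(\varphi^j(\cdot,k)\in\cA\) as in Proposition~\ref{propCompactness}.
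\end{itemize}
Both \(\delta^1_\pm\) and \(\delta^2_\pm\) solve the equation in \eqref{eqDelta} with the coefficient \(\tau\). The next lemma is a local version of the degree argument in \cite[Section~8]{AP}.

\begin{lemma}\label{lemDegree}
We have \(\delta^1_\pm=\delta^2_\pm\) in \(P\times\CC\).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemDegree}]
We fix a sign and omit it. Let \(z_0\in P\) and let \(C\) be a good circle around \(z_0\). For \(z\in C\), define
\[
g(z,k)=\delta^1(z,k)-\delta^2(z_0,k)
\quad\text{and}\quad
d_n(z,k)=\Phi_n(z,k)-\Phi_n(z_0,k).
\]
We combine the last assertion of Lemma~\ref{lemLogarithm} with Proposition~\ref{propPhases}, for \(K=C\cup\{z_0\}\). For every large \(R\), we find \(n\) such that
\begin{equation}\label{eqRouche}
|g(z,k)-ik\,d_n(z,k)|<cR\le|k\,d_n(z,k)|\quad\text{for \(z\in C\) and \(|k|=R\).}
\end{equation}

We first fix \(z\in C\) and let \(k\) vary. The winding number of \(d_n(z,\cdot)\) along \(\{|k|=R\}\) is zero. Indeed, phases are injective, so this number does not change when \((z,z_0)\) is moved to \((7,0)\) through pairs of distinct points. For the latter pair, \(|d_n-7|\le6\) by \eqref{eqBounds}. By \eqref{eqRouche}, \(g(z,\cdot)\) thus has winding number one.

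On the other hand, the equations for \(\delta^1\) and \(\delta^2\) give \(|\partial_{\bar k}g|\le2|k||g|\). By the similarity principle, in any disc \(g(z,\cdot)\) is the product of a holomorphic function and the exponential of a continuous one. It therefore has exactly one zero in \(\{|k|\le R\}\), and this zero is \(k=0\).

We now fix \(k\) and let \(z\) vary. We have just seen that \(g\) has no zero in \(C\times\{0<|k|\le R\}\). Hence the winding number of \(g(\cdot,k)\) along \(C\) is the same for all \(0<|k|\le R\). For \(|k|=R\) it is nonzero, by \eqref{eqRouche} and because \(\Phi_n(\cdot,k)\) is a homeomorphism. Thus \(\delta^2(z_0,k)\) lies in the convex hull of \(\delta^1(C,k)\). As \(R\) is arbitrarily large, for every \(k\) we get
\[
|\delta^2(z_0,k)-\delta^1(z_0,k)|\le\max_{z\in C}|\delta^1(z,k)-\delta^1(z_0,k)|.
\]
The right-hand side tends to zero as \(C\) shrinks to \(z_0\).
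\end{proof}

\begin{proof}[Proof of Proposition~\ref{propDisc}]
We first show that
\begin{equation}\label{eqEqualInP}
h_1=h_2\quad\text{almost everywhere in \(P\).}
\end{equation}
Fix an integer \(k\ge1\). Since \(f_+=\re u_++i\im u_-\), Lemma~\ref{lemDegree} gives \(e^{ik\varphi^1}=e^{ik\varphi^2}\) in \(P\). Thus \(\varphi^1-\varphi^2\) takes countably many values, and \(\nabla\varphi^1=\nabla\varphi^2\) almost everywhere in \(P\).

For real \(k\), equation \eqref{eqBeltrami} for \(e^{ik\varphi}\) reads \(\dbar\varphi=-\mu\,e^{-2ik\re\varphi}\,\overline{\partial\varphi}\). We multiply it by \(h\) and pass to the limit. The coefficients converge pointwise and boundedly in \(P\), and the weighted gradients converge weakly. Hence, almost everywhere in \(P\),
\[
|\dbar\varphi^j|=\frac{1-h_j^2}{1+h_j^2}\,|\partial\varphi^j|,\qquad j=1,2.
\]
It follows that \(\nabla\varphi^1(\cdot,k)=0\) almost everywhere in \(\{\eta>0\}\), where
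\[
\eta=\min\{h,|h_1-h_2|\}\in W^{1,2}(\CC).
\]

Suppose that \(\{\eta>0\}\) has positive measure. On almost every horizontal line, \(\eta\) is absolutely continuous, and so are the truncations \eqref{eqTruncation} of \(\varphi^1(\cdot,k)\) for all integers \(k\ge1\) and all rational \(t>0\). By Fubini's theorem, we can find a segment on which \(\inf\eta>0\) and every \(\varphi^1(\cdot,k)\) is constant. This contradicts Proposition~\ref{propPhases}~(ii), and \eqref{eqEqualInP} follows.

The function \(\min\{h_1,h_2\}\) belongs to \(L^2(m_1+m_2)\). By Lemma~\ref{lemSplit}~(ii), \(P\) splits its product with any cut-off function in \(\DD\). Since \(P\supset\{|z|>1/2\}\), we deduce from \eqref{eqEqualInP} that
\[
\chi_Ph_j=\chi_P\min\{h_1,h_2\}\in W^{1,2}\loc(\CC).
\]
In other words, \(P\) splits \(h_j\). Lemma~\ref{lemSplit}~(i), applied to \(m_j\), gives \(h_j=0\) almost everywhere outside \(P\). Hence \(h_1=h_2\).
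\end{proof}

\section{Proofs of Theorems~\ref{thmUniqueness} and~\ref{thmStability} and their corollaries}\label{secProofs}

For a capacitary measure \(m\) in \(\Omega\), let \(R_mf\) be the minimizer of \(Q_m(v)-2\int_\Omega fv\) in \(W_0^{1,2}(\Omega)\). Functions in \(L^2(O)\) are extended by zero.

\begin{proposition}\label{propMeasures}
Let \(m_1,m_2\) be capacitary measures in \(\Omega\) and let \(O\subset\Omega\) be open. If \(R_{m_1}f=R_{m_2}f\) in \(O\) for every \(f\in L^2(O)\), then \(R_{m_1}f=R_{m_2}f\) in \(\Omega\) for every \(f\in L^2(O)\).
\end{proposition}

\begin{proof}
For \(w\in L^2(O)\), let
\[
T_j(w)=\inf\bigl\{Q_{m_j}(v):v\in W_0^{1,2}(\Omega),\ v=w\ \text{in \(O\)}\bigr\}\in[0,+\infty].
\]
The infimum is attained when it is finite, and \(T_j\) is convex and lower semicontinuous. Moreover,
\begin{equation}\label{eqLegendre}
\sup_{w\in L^2(O)}\Bigl(2\int_Ofw-T_j(w)\Bigr)=\int_Of\,R_{m_j}f.
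\end{equation}
By convex duality, \(T_1=T_2\). If \(\psi\) has compact support in \(O\), then \(T_j(\psi)=Q_{m_j}(\psi)\). Using cut-off functions that increase to \(\chi_U\), we deduce that
\begin{equation}\label{eqInside}
\int_U\psi^2\dif m_1=\int_U\psi^2\dif m_2\quad\text{for every open \(U\subset O\) and \(\psi\in W_0^{1,2}(\Omega)\).}
\end{equation}

Take a disc \(B_{3s}(a)\Subset O\), and let \(\widetilde m_j\) be the restriction of \(m_j\) to \(\Omega\setminus\overline{B_{2s}(a)}\).

\begin{Claim}
For every \(v_1\in W_0^{1,2}(\Omega)\cap L^2(\widetilde m_1)\), there exists \(v_2\in W_0^{1,2}(\Omega)\) such that \(v_2=v_1\) in \(O\) and \(Q_{\widetilde m_2}(v_2)\le Q_{\widetilde m_1}(v_1)\).
\end{Claim}

\begin{proof}[Proof of the Claim]
Let \(\theta\) be a smooth function equal to \(0\) in \(\overline{B_{2s}(a)}\) and to \(1\) outside \(B_{3s}(a)\). Then \(Q_{m_1}(\theta v_1)\) is finite. Since \(T_1=T_2\), there exists \(w\in W_0^{1,2}(\Omega)\) with \(w=\theta v_1\) in \(O\) and \(Q_{m_2}(w)\le Q_{m_1}(\theta v_1)\). By \eqref{eqInside}, the contributions of \(O\) to both sides are equal. The inequality thus holds for the contributions of \(\Omega\setminus O\). Using \eqref{eqInside} once more, with \(U=O\setminus\overline{B_{2s}(a)}\), we see that \(v_2=w+(1-\theta)v_1\) has the required properties.
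\end{proof}

The inversion \(z=s/(x-a)\) maps the exterior of \(B_s(a)\), including the point at infinity, onto \(\DD\). It preserves the Dirichlet integral. Let \(m_j^*\) be the image of \(\widetilde m_j\), plus the potential \(+\infty\) on the image of the complement of \(\Omega\). As \(\partial\Omega\) is smooth, this last term encodes the zero boundary condition. Each \(m_j^*\) is a capacitary measure carried by \(B_{1/2}\). By the Claim and its counterpart with the indices exchanged, the forms \(\Lambda_j\) of these measures coincide. By Proposition~\ref{propDisc}, they have the same gauge \(h\).

Testing both equations with \(h\phi\), for \(\phi\in C_c^\infty(\DD)\), we find that the finite measures \(h^2m_1^*\) and \(h^2m_2^*\) are equal. In the variable \(x\), this implies that \(m_1=m_2\) on the Borel subsets of \(\{h>0\}\cap(\Omega\setminus O)\).

Let \(f\) be bounded and supported in \(B_s(a)\). Then \(R_{m_j}f\) is bounded and, after the inversion, it solves a homogeneous equation in \(\DD\) with a measure that is at least \(m_j^*\). By Proposition~\ref{propGauge}, \(|R_{m_j}f|\le Ah\) outside \(B_s(a)\). Together with \eqref{eqInside}, this shows that \(Q_{m_1}(\psi)=Q_{m_2}(\psi)\) both for \(\psi=R_{m_1}f\) and for \(\psi=R_{m_2}f\). By uniqueness of the minimizers, \(R_{m_1}f=R_{m_2}f\). As the disc varies, such functions \(f\) span a dense subspace of \(L^2(O)\).
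\end{proof}

Under the assumptions of the proposition, let \(u=R_{m_1}\chi_O=R_{m_2}\chi_O\). Testing both equations with \(u\phi\), for \(\phi\in C_c^\infty(\Omega)\), gives
\begin{equation}\label{eqMeasuresEqual}
u^2m_1=u^2m_2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thmUniqueness}]
Assume that \(G_1=G_2\) in \(O\times O\). Let \(D\) be a component of \(V_1\) that intersects \(O\). The set \(E=D\cap O\) has positive measure. By Proposition~\ref{propMeasures}, \(\zeta_{\chi_E}\) is the same function for both potentials. By \eqref{eqOP}, \(D=\{\zeta_{\chi_E}>0\}\) is then a union of components of \(V_2\) that intersect \(O\). By symmetry, each of these is a union of components of \(V_1\), and so equals \(D\). Finally, \eqref{eqOP} and \eqref{eqMeasuresEqual} give \(V_1=V_2\) almost everywhere in \(D\).

Conversely, let \(f\) be bounded and vanish outside \(O\). For both potentials we have \(|\zeta_f|\le\norm f_{L^\infty}\zeta_{\chi_O}\), so \(\zeta_f\) vanishes outside the components that intersect \(O\). The two functionals agree on functions with this property. Hence they have the same minimizer.
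\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmStability}]
We use the compactness theorem of Dal~Maso and Mosco~\cite{DM}; see also \cite[Chapter~4]{BB}. It states that every sequence \((m_n)\) of capacitary measures in \(\Omega\) has a subsequence along which \(R_{m_n}f\to R_mf\) in \(L^2(\Omega)\) for every \(f\in L^2(\Omega)\), where \(m\) is again a capacitary measure.

These operators are symmetric and uniformly bounded from \(L^2(\Omega)\) to \(W_0^{1,2}(\Omega)\). By Rellich's theorem, they converge in operator norm. Their \(i\)-th eigenvalue is at most that of \(R_0\), which is \(O(1/i)\). Hence they also converge in the Hilbert--Schmidt norm, that is, their kernels converge in \(L^2(\Omega\times\Omega)\).

Let \(\omega(t)\) be the supremum of \(\norm{G_1-G_2}_{L^2(\Omega\times O)}\) over all pairs of capacitary measures with \(\norm{G_1-G_2}_{L^2(O\times O)}\le t\). This function is bounded and nondecreasing. If it did not tend to zero at \(0\), compactness would give two capacitary measures whose kernels agree in \(O\times O\) but not in \(\Omega\times O\). This is excluded by Proposition~\ref{propMeasures}.
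\end{proof}

For the corollaries we recall Ancona's strong maximum principle~\cite{Ancona,BP}. If \(V\) is locally summable, then a nontrivial nonnegative supersolution for \(-\Delta+V\) vanishes only on a set of \(W^{1,2}\) capacity zero.

\begin{proof}[Proof of Corollary~\ref{corConvergence}]
Let \(m\) be the limit of a subsequence of \((V_n\dif x)\), as in the previous proof. Proposition~\ref{propMeasures} applies to \(m\) and \(V\dif x\). By Ancona's theorem, the function \(u\) in \eqref{eqMeasuresEqual} is positive outside a set of capacity zero. Hence \(m=V\dif x\), and the entire sequence \((G_n)\) converges to \(G\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corBoundary}]
Fix \(g\) with compact support in \(\Gamma\) and finite energy, and let \(u_1,u_2\) be the minimizers. Take a smooth bounded domain \(\Omega'\supset\Omega\) such that \(\Omega'\cap\partial\Omega\) is a relatively compact subarc of \(\Gamma\) containing the support of \(g\). Let \(O=\Omega'\setminus\overline\Omega\), extend \(V_j\) by zero to \(O\), and let \(m_j=V_j\dif x\) in \(\Omega'\).

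The functional \(T_j(w)\) is the sum of \(\int_O|\nabla w|^2\) and of the value of \(\Lambda_{V_j}\) at the trace of \(w\). Hence \(T_1=T_2\). By \eqref{eqLegendre} and Proposition~\ref{propMeasures}, \(R_{m_1}f=R_{m_2}f\) in \(\Omega'\) for every \(f\in L^2(O)\), and this function has the same energy for both measures.

The closure of \(\{R_{m_j}f:f\in L^2(O)\}\) in the energy norm is therefore the same space for \(j=1\) and \(j=2\). It is the orthogonal complement of the functions that vanish in \(O\), so it consists of the functions that minimize \(Q_{m_j}\) for given values in \(O\). Extend \(u_1\) and \(u_2\) to elements of \(W_0^{1,2}(\Omega')\) by the same function in \(O\). Both extensions belong to this space, and so \(u_1=u_2=u\).

Testing with \(u\phi\), for \(\phi\in C_c^\infty(\Omega)\), gives \(V_1u^2=V_2u^2\). If \(V_1\in L^1(\Omega)\), we take \(g\) smooth, nonnegative and nontrivial. Then \(u>0\) almost everywhere, by Ancona's theorem.
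\end{proof}

\end{document}
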